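\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Que}[Thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title{Configuration spaces determine closed orientable 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for any fixed $n\ge2$, a closed orientable 3-manifold is
determined up to homeomorphism by the homotopy type of its ordered, or
unordered, configuration space of $n$ points. Lens spaces are already told
apart by the rational homotopy type of the universal covering of this space.
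This answers a question of Longoni and Salvatore.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_n(M)$ be the space of ordered $n$-tuples of distinct points of a
manifold $M$, and let $C_n(M)=F_n(M)/\Sigma_n$. Longoni and Salvatore
\cite{LS} discovered that, for each $n\ge2$, the homotopy types of these
spaces distinguish the homotopy equivalent lens spaces $L_{7,1}$ and
$L_{7,2}$. Their paper ends by raising the following

\begin{Que}\label{que}
Are two 3-dimensional lens spaces with homotopy equivalent configuration
spaces necessarily homeomorphic?
\end{Que}

Several results point to a positive answer. Miller \cite{Mi} computed the
Massey products of the universal covering of $F_2(L)$ for all lens spaces $L$.
Evans-Lee and Saveliev \cite{ES} combined his computation with
Cheeger--Simons characters, and separated further individual pairs with the
help of a computer. Naef, Rivera and Wahl \cite[Theorem 2.11]{NRW}, extending
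\cite{N}, proved that the loop coproduct distinguishes 3-dimensional lens
spaces, and Naef and Safronov \cite{NS} related it to Whitehead torsion in
general. The coproduct, however, is built from $F_2(M)$ together with its maps
from the unit tangent bundle and to $M\times M$, and an arbitrary homotopy
equivalence is not required to respect these maps. For simply connected
manifolds the known results go in the direction of homotopy invariance; see
\cite{I} and the references there.

We answer Question~\ref{que} affirmatively, and show that the answer is not
special to lens spaces. \emph{If $M$ and $M'$ are closed connected orientable
3-manifolds, and $F_n(M)\simeq F_n(M')$ or $C_n(M)\simeq C_n(M')$ for a single
$n\ge2$, then $M$ and $M'$ are homeomorphic} (Theorem~\ref{thm:main}). When
$M$ and $M'$ are lens spaces, a rational homotopy equivalence between the
universal coverings of the configuration spaces is enough
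(Theorems~\ref{thm:two} and~\ref{thm:n}).

The difficulty is to control what a homotopy equivalence does to the
2-spheres linking the diagonals. For a lens space we will characterize these
spheres by Whitehead products. The Whitehead products then record on which
triples two cyclic orders of the fundamental group disagree, and this
determines the lens space. For a lens space occurring in a connected sum we
will use instead a cup product with values in a finite group, which survives
the removal of a ball. The remaining cases rest on geometrization.

\section{Configuration spaces of lens spaces}\label{sec:lens}

We begin with notation for any closed connected oriented 3-manifold $M$, with
fundamental group $\pi$. By general position the universal covering
$\wt F_n(M)$ of $F_n(M)$ consists of the tuples $(y_1,\dots,y_n)\in\wt M^n$
whose entries lie in distinct $\pi$-orbits. Its deck group is $\pi^n$. Maps
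forgetting points are bundles \cite{FN}. They have sections, obtained by
inserting points very near $y_1$ along a nowhere zero vector field.

For $i\ne j$ and $\gamma\in\pi$, the \emph{meridian}
$\mu_{ij}(\gamma)\in H_2(\wt F_n(M))=\pi_2(F_n(M))$ is the class obtained by
letting $y_j$ run over the oriented boundary of a small ball around
$\gamma y_i$, the other points being fixed. We have
\begin{equation}\label{eq:mer}
\mu_{ji}(\gamma^{-1})=-\mu_{ij}(\gamma),\qquad
(g_1,\dots,g_n)\,\mu_{ij}(\gamma)=\mu_{ij}(g_j\gamma g_i^{-1}).
\end{equation}

Now let $G=\Z_m$, written additively, and $\zeta=e^{2\pi i/m}$. Given units
$q_1,q_2\in\Z_m$, called weights, let $G$ act on $S^3\subset\C^2$ by
\[
g(x_1,x_2)=(\zeta^{q_1g}x_1,\zeta^{q_2g}x_2).
\]
The quotient is a lens space $L$; for the weights $1,q$ it is $L_{m,q}$.
Exchanging the weights, or changing the sign of one of them, gives an
equivariantly isometric action. Multiplying both by a unit does not change
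$L$. In particular there is only one lens space for each $m\le4$, and until
the end of Section~\ref{sec:cup} we assume $m\ge5$.

The space $X=\wt F_2(L)$ is the complement in $S^3\times S^3$ of the diagonals
$\Delta_g=\{(x,gx)\}$, $g\in G$. The first projection makes it a bundle over
$S^3$ with fiber $W=S^3\setminus Gx\simeq\vee_{m-1}S^2$. For a small
$\delta>0$ we have sections
\[
s_g(x)=(x,e^{i\delta}gx),\qquad g\in G.
\]
The group $\pi_2(X)=\pi_2(W)$ is generated by the meridians
$\mu_g=\mu_{12}(g)$, with the single relation $\sum_g\mu_g=0$.

An embedding of a finite set in the circle defines a \emph{cyclic order}. We
regard it as the function on triples that is $1$ on counterclockwise triples,
$-1$ on clockwise ones, and $0$ on triples with a repetition. For a unit $q$,
let $\ep_q$ be the cyclic order on $G$ defined by $g\mapsto\zeta^{qg}$. The
neighbors of $g$ in this order are $g\pm q^{-1}$, so $\ep_q=\pm\ep_{q'}$ if
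and only if $q=\pm q'$. Both of our invariants will lead to the following
situation.

\begin{Prop}\label{prop:orders}
Suppose that $q_1\ne\pm q_2$, and that $\eta_1,\eta_2$ are cyclic orders on $G$
with $\eta_1\eta_2=\pm\ep_{q_1}\ep_{q_2}$. Then, after possibly exchanging
$\eta_1$ and $\eta_2$, we have $\eta_1=\pm\ep_{q_1}$ and
$\eta_2=\pm\ep_{q_2}$.
\end{Prop}

\begin{proof}
A set $A$ of vertices of a graph is a \emph{module} if each vertex outside $A$
is adjacent to all or to none of the vertices of $A$. A graph and its
complement have the same modules. We use a theorem of Gallai \cite{Ga}: a
finite graph in which every proper module has at most one vertex admits at
most one transitive orientation, up to reversal.

We may assume $q_1=1$, $q_2=q$ and $\eta_1\eta_2=\ep_1\ep_q$. Put $r=q^{-1}$.
Plot each $k\in G\setminus0$ at $(k,qk)\in\{1,\dots,m-1\}^2$, and let $\Gamma$
be the graph joining two points when the segment between them has negative
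slope. Thus $a,b$ are adjacent exactly when $(\ep_1\ep_q)(0,a,b)=-1$.

Let $A$ be a module with at least two vertices, and let $R$ be the smallest
rectangle with sides parallel to the axes that contains $A$. A vertex directly
above or below $R$ would be adjacent to exactly one of the leftmost and the
rightmost vertices of $A$, so there is none. Likewise there is no vertex
directly to the left or right of $R$. Hence the set $A^*$ of vertices in $R$ is
an arc for both $\ep_1$ and $\ep_q$. The second property gives
$|A^*\setminus(A^*+r)|=1$. Since $r\ne0,\pm1$, an arc for $\ep_1$ with between
$2$ and $m-2$ elements does not satisfy this equation. So $A^*=G\setminus0$,
which means that $A$ contains the four extreme vertices $\pm1,\pm r$.

Suppose some vertex $x$ is not in $A$. Then $A$ lies in two opposite quadrants
centered at $x$, and the part of $A$ in each quadrant is again a module. One
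of the two parts has at least two vertices, but neither contains both $1$ and
$-1$. This contradicts the previous paragraph. Therefore Gallai's theorem
applies to $\Gamma$ and to its complement.

The graph $\Gamma$ consists of the pairs on which the linear orders
$\ep_1(0,\cdot,\cdot)$ and $\ep_q(0,\cdot,\cdot)$ disagree. Thus
$\ep_1(0,\cdot,\cdot)$ orients both $\Gamma$ and its complement transitively,
and for the same reason so does $\eta_1(0,\cdot,\cdot)$. These two linear
orders must then agree up to one sign on $\Gamma$, and up to one sign on the
complement. So $\eta_1(0,\cdot,\cdot)$ is $\pm\ep_1(0,\cdot,\cdot)$ or
$\pm\ep_q(0,\cdot,\cdot)$. A cyclic order is determined by the triples
containing $0$, and the result follows.
\end{proof}

\section{Whitehead products}

In this section and the next, homotopy groups are tensored with $\Q$. Put
$V=\pi_2(X)$. Its dual $V^*$ is the space of functions $G\to\Q$ with sum zero.
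We write $\chi_a$ for the characteristic function of $a\in G$.

By Hilton's theorem \cite{H}, the homotopy groups of $W$ form the free graded
Lie algebra on $V$ under the Whitehead product. So $\pi_3(W)=[V,V]$ is the
symmetric square $S^2V$. We identify it with the space of symmetric bilinear
forms on $V^*$, in such a way that $B(\alpha,\alpha)$ is the Hopf invariant of
the image of $B$ under a map $W\to S^2$ inducing $\alpha$ on $\pi_2$. Next,
$\pi_4(W)$ is the quotient of $S^2V\otimes V$ by the Jacobi relations, which
span the totally symmetric tensors. Thus, for $B_g\in S^2V$,
\begin{equation}\label{eq:jacobi}
\sum_g[B_g,\mu_g]=0\iff
\sum_g\alpha(g)B_g(\beta,\gamma)\text{ is symmetric in }
\alpha,\beta,\gamma\in V^*.
\end{equation}
Because $X\to S^3$ has a section, $\pi_*(W)$ injects into $\pi_*(X)$, and
$\pi_3(X)=S^2V\oplus\Q s_0$.

We identify $(x_1,x_2)$ with the quaternion $x_1+x_2j$, and choose the sign of
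the Hopf invariant so that $x\mapsto xix^{-1}$ has invariant $1$. Set
$c(g,a,b)=1$ if $(\ep_{q_1}\ep_{q_2})(g,a,b)=-1$, and $c(g,a,b)=0$ otherwise.
This is a symmetric function on $G^3$. Define $Q_g\in S^2V$ by
\[
Q_g(\alpha,\beta)=-\frac12\sum_{a,b\in G}c(g,a,b)\,\alpha(a)\beta(b).
\]
The next statement is a homotopy counterpart of the Massey product
computations in \cite{LS,Mi}.

\begin{Prop}\label{prop:wh}
For all $g,h\in G$ we have $[s_g,\mu_g]=0$ and $s_g-s_h=Q_g-Q_h$.
\end{Prop}

\begin{proof}
View $S^2$ as the unit imaginary quaternions. The map $S^3\times S^2\to X$,
$(x,u)\mapsto(x,e^{\delta u}gx)$, restricts to $s_g$ and $\pm\mu_g$ on the
two factors. This gives the first equation.

For $a\ne b$ define $\varphi:X\to\R^3\setminus0\simeq S^2$ by
\[
\varphi(x,y)=\Imag\bigl((bx-y)(ax-y)^{-1}\bigr).
\]
The value is nonzero because three distinct points of a sphere are not
collinear. For fixed $x$, the map
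$y\mapsto(bx-y)(ax-y)^{-1}=1+(bx-ax)(ax-y)^{-1}$ takes $S^3\setminus\{ax\}$
homeomorphically onto a hyperplane that meets the real axis only at $0$. So
$\varphi(x,\cdot)$ extends to a homeomorphism
$S^3\setminus\{ax,bx\}\to\R^3\setminus0$, and $\varphi$ induces
$\pm(\chi_b-\chi_a)$ on $V$.

We compute the Hopf invariant of $\varphi s_g$. For $y=e^{i\delta}gx$ we have
\[
ax-y=(u_1x_1,u_2x_2),\qquad bx-y=(z_1u_1x_1,z_2u_2x_2),
\]
with constants $u_k\in\C\setminus0$ and $z_k\in\C\setminus\R$. The sign of the
imaginary part of $z_k$ is the orientation of the triangle
$(e^{i\delta}\zeta^{q_kg},\zeta^{q_ka},\zeta^{q_kb})$. The two signs are
different exactly when $c(g,a,b)=1$; note that they agree if $g=a$ or $g=b$.
Deform $u_k$ to $1$ in $\C\setminus0$, and $z_k$ to $\pm i$ in its half-plane.
The two vectors remain independent over $\R$, so this is a homotopy of
$\varphi s_g$. It ends at a constant map if the signs agree, and at
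$x\mapsto\pm xix^{-1}$ otherwise. The antipodal map of $S^2$ preserves Hopf
invariants, so the Hopf invariant of $\varphi s_g$ is
\[
c(g,a,b)=Q_g(\chi_b-\chi_a,\chi_b-\chi_a).
\]
A quadratic form on $V^*$ is determined by its values on the vectors
$\chi_b-\chi_a$. This gives the second equation.
\end{proof}

\begin{Def}
A vector $v\in V$ is \emph{peripheral} if $[s,v]=0$ for some $s\in\pi_3(X)$
that does not belong to $[V,V]$.
\end{Def}

The set of peripheral vectors is preserved by rational homotopy equivalences,
and it contains the meridians.

\section{The rational homotopy type of $\wt F_2(L)$}

\begin{Thm}\label{thm:two}
If $L,L'$ are lens spaces and $\wt F_2(L)$, $\wt F_2(L')$ are rationally
homotopy equivalent, then $L$ and $L'$ are homeomorphic.
\end{Thm}

\begin{proof}
We first find all peripheral vectors when $L=L_{m,q}$ and $2\le q\le m-2$. Put
$r=q^{-1}$. Following \cite{LS} we work with the classes
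$a_k=\chi_k-\chi_{k-1}\in V^*$.

\begin{Lem}\label{lem:arc}
For $i\ne j$, the number $Q_g(a_i,a_j)$ has the same value $E_{ij}$ for all $g$
in the arc $\{j,j+1,\dots,i-1\}$. If $j-i=\pm r$, then $E_{ij}\ne E_{ji}$.
\end{Lem}

\begin{proof}
For any point $z$ of the circle defining $\ep_q$, consider
\[
S_{ij}=\sum_{a,b}\ep_q(z,a,b)\,a_i(a)a_j(b).
\]
It does not depend on $z$, by the cocycle identity
\[
\ep_q(z,a,b)-\ep_q(z',a,b)=\ep_q(z,z',b)-\ep_q(z,z',a)
\]
and the fact that $a_i$ and $a_j$ have sum zero. Clearly $S_{ji}=-S_{ij}$.

We may assume that the arc has at least two elements. For $g$ in the arc,
insert a new point $\hat g$ in both cyclic orders: immediately before $g$ if
$g=i-1$, and immediately after $g$ otherwise. For $a\ne b$ we have
$2c(g,a,b)=1-(\ep_1\ep_q)(\hat g,a,b)$, even if $g\in\{a,b\}$. If moreover
$a\in\{i-1,i\}$ and $b\in\{j-1,j\}$, then $\ep_1(\hat g,a,b)=1$. Hence
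\[
4Q_g(a_i,a_j)=S_{ij}+\sum_a a_i(a)a_j(a),
\]
which proves the first claim.

Let $j=i+r$. The elements $i,j,i-1,j-1$ are distinct, and occur in this order
for $\ep_q$, since their positions relative to $i$ are $0,1,m-q,m-q+1$. Taking
$z$ just before $i$ gives $S_{ij}=2$. So $E_{ij}=1/2$ and $E_{ji}=-1/2$.
\end{proof}

\begin{Lem}\label{lem:per}
Every peripheral vector is a multiple of a meridian.
\end{Lem}

\begin{proof}
Let $v=\sum v_g\mu_g$ and $[s,v]=0$, with $s\notin S^2V$. After rescaling $s$,
Proposition~\ref{prop:wh} gives $s_g-s=Q_g+w$, with $w\in S^2V$ independent of
$g$. It also gives $\sum_g v_g[s_g-s,\mu_g]=0$. By \eqref{eq:jacobi} the form
\[
T(\alpha,\beta,\gamma)=\sum_g v_g\,\alpha(g)\,(Q_g+w)(\beta,\gamma)
\]
is symmetric. Put $d_k=v_k-v_{k-1}$ and $D_{ij}=E_{ij}+w(a_i,a_j)$. If
$\ep_1(i,j,k)=1$, then $k-1$ and $k$ both lie in the arc of
Lemma~\ref{lem:arc}, and so $T(a_k,a_i,a_j)=d_kD_{ij}$. Therefore
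\[
d_kD_{ij}=d_iD_{jk}=d_jD_{ki}\qquad\text{whenever }\ep_1(i,j,k)=1.
\]
Let $i,j,k,l$ be distinct and occur in this order for $\ep_1$. Using in turn
the triples $(i,j,k)$, $(i,j,l)$ and $(i,k,l)$, we find
\[
d_jd_lD_{ki}=d_kd_lD_{ij}=d_jd_kD_{li}=d_jd_lD_{ik}.
\]
Since $w$ is symmetric, Lemma~\ref{lem:arc} shows that $d_jd_l=0$ if
$k-i=\pm r$.

Any two distinct nonconsecutive elements of $G$ can be named $j$ and $l=j+e$
with $2\le e\le m/2$. Choose $p\equiv\pm r$ with $2\le p\le m/2$, and put
$k=j+1$, $i=k-p$. Then $i<j<k<l<i+m$, and so $d_jd_l=0$. As $m\ge5$, it
follows that $d$ is supported on a set $\{g,g+1\}$. Hence the coefficients
$v_h$ with $h\ne g$ are all equal, and $v$ is a multiple of $\mu_g$.
\end{proof}

We can now compare $L$ and $L'$, marking with a prime the objects attached to
$L'$. Since $\dim V=m-1$, we have $m=m'$. For $L_{m,1}$ the function $c$
vanishes, so all the $s_g$ are equal and every vector is peripheral. By
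Lemma~\ref{lem:per}, either both manifolds are homeomorphic to $L_{m,1}$, or
$q_1\ne\pm q_2$ and $q_1'\ne\pm q_2'$. Assume the latter.

A rational equivalence $f$ then satisfies $f_*\mu_g=\lambda_g\mu'_{\sigma g}$
for some bijection $\sigma$ of $G$. The relation $\sum\mu_g=0$ forces the
$\lambda_g$ to have a common value $\lambda\ne0$. Since $f_*$ maps $[V,V]$ onto
$[V',V']$, there is $\kappa\ne0$ with
\[
f_*s_g=\kappa s'_{\sigma g}+B_g,\qquad B_g\in S^2V',
\]
for all $g$. We have $[B_g,\mu'_{\sigma g}]=0$. By \eqref{eq:jacobi} this
implies $B_g(\beta,\beta)=0$ whenever $\beta(\sigma g)=0$. For distinct
$g,h,a,b$, evaluate the quadratic form $f_*(s_g-s_h)$ at
$\beta=\chi_{\sigma b}-\chi_{\sigma a}$. We get
\[
\lambda^2\bigl(c(g,a,b)-c(h,a,b)\bigr)=
\kappa\bigl(c'(\sigma g,\sigma a,\sigma b)-c'(\sigma h,\sigma a,\sigma b)\bigr).
\]
So $\lambda^2c-\kappa\,\sigma^*c'$ is constant on triples of distinct elements.
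On these triples $c$ takes both values $0$ and $1$, and hence $\sigma^*c'$ is
$c$ or $1-c$. In other words
$\sigma^*\ep_{q_1'}\,\sigma^*\ep_{q_2'}=\pm\ep_{q_1}\ep_{q_2}$.

By Proposition~\ref{prop:orders}, after exchanging the weights of $L'$ if
necessary, $\sigma^*\ep_{q_k'}=\pm\ep_{q_k}$ for $k=1,2$. The equation for
$k=1$ says that $\sigma$ is an isomorphism of polygons, so
$\sigma(g)=ug+g_0$ with $u$ a unit. Then $q_k=\pm uq_k'$ for $k=1,2$, and $L$
is homeomorphic to $L'$.
\end{proof}

\section{Cup products for punctured lens spaces}\label{sec:cup}

We return to integer coefficients. Let $G$ act diagonally on $X$, so that
$X/G$ is a bundle over $L$ with fiber $W$.

The group $G$ lies in the torus of diagonal unitary matrices. For $a\ne b$ let
$\gamma$ be the following path from $a$ to $b$ in this torus: first the entry
$\zeta^{q_1a}$ turns counterclockwise until it reaches $\zeta^{q_1b}$, and then
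the entry $\zeta^{q_2a}$ turns counterclockwise until it reaches
$\zeta^{q_2b}$. The map $(s,x)\mapsto(x,\gamma(s)x)$ defines a 4-chain in
$(S^3\times S^3)/G$ with boundary $\Delta_b/G-\Delta_a/G$. Its Poincar\'e dual
is a class on the complement of these two diagonals, and restricts to a class
$\omega_{ab}\in H^2(X/G)$. With a suitable sign convention, $\omega_{ab}$
induces $\chi_b-\chi_a$ on $\pi_2(X)$. These chains are variants of those in
\cite{LS}; intersection counts like the one below also occur in the coproduct
computations of \cite{N,NRW}.

Let $P$ be the complement of an open ball in a lens space with group $G$ and
arbitrary weights. Then $H^2(P)=H^2(G)\cong\Z_m$. On triples of distinct
elements put $e_q=(1+\ep_q)/2\in\{0,1\}$.

\begin{Lem}\label{lem:cup}
There is a generator $t$ of $H^2(G)$, independent of all weights, with the
following property. Let $a,g,b$ be distinct, and let
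$\psi:P\times S^2\to X/G$ be covered by a $G$-equivariant map that sends
$[S^2]$ to $\pm\mu_g$. Then
\[
\psi^*\omega_{ab}|_P=\bigl(q_2\,e_{q_1}(a,g,b)+q_1\,e_{q_2}(a,g,b)\bigr)\,t.
\]
\end{Lem}

\begin{proof}
By the Leray--Hirsch theorem
\[
\omega_{ab}\cup\omega_{ag}=\sum_{k\ne a}\kappa_k\cup\omega_{ak}
\]
for some $\kappa_k\in H^2(L)=H^2(G)$. Let $u$ generate $H^2(S^2)$ and put
$\lambda_k=\psi^*\omega_{ak}|_P$. Then $\psi^*\omega_{ak}=\lambda_k$ for
$k\ne g$, while $\psi^*\omega_{ag}=\lambda_g\pm u$. Since $H^4(P)=0$, pulling
back the displayed relation gives $\lambda_b\cup u=\kappa_g\cup u$. Thus
$\lambda_b=\kappa_g$ in $H^2(G)$, independently of $P$ and $\psi$.

We may therefore take $P\subset L$, and take for $\psi$ the restriction of the
boundary $L\times S^2$ of a tubular neighborhood of $\Delta_g/G$; recall that
$L$ is parallelizable. Then $\lambda_b$ is dual to the intersection of our
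4-chain with $\Delta_g/G\cong L$, which is given by $\gamma(s)x=gx$.

On the first part of the path this equation reads
\[
(\gamma_1(s)-\zeta^{q_1g})x_1=0,\qquad(\zeta^{q_2a}-\zeta^{q_2g})x_2=0.
\]
It has solutions exactly when $e_{q_1}(a,g,b)=1$, and they form the circle
$x_2=0$. The first entry crosses $\zeta^{q_1g}$ counterclockwise and the second
equation is complex linear. So the intersection is transverse and, up to a
universal sign, the circle is cooriented by the complex coordinate $x_2$. This
coordinate is a section of the line bundle on $L$ associated with the
character $k\mapsto\zeta^{q_2k}$. Hence the circle is dual to $q_2t$, where
$t$ is, up to the universal sign, the Chern class of $k\mapsto\zeta^k$.
Exchanging $x_1$ and $x_2$ preserves the orientation of $S^3$, so the second
part of the path contributes $e_{q_2}(a,g,b)\,q_1t$ in the same way.
\end{proof}

Let $K\subset S^3$ be the preimage of the complement of a closed ball in $L$,
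and put $X^\circ=X\cap(K\times K)$. This space is simply connected, and the
meridians $\mu_g$ are defined in $H_2(X^\circ)$.

\begin{Prop}\label{prop:punct}
Let $L'$ have group $G$ and weights $q_1',q_2'$. Suppose that a map
$\Psi:X^\circ\to X'=\wt F_2(L')$ is equivariant for the diagonal actions of
$G$, and that $\Psi_*\mu_g=\nu\mu_g'$ for all $g$, with a fixed sign $\nu$.
Then the weights of $L$ and $L'$ agree up to order and signs.
\end{Prop}

\begin{proof}
Consider $\xi_{ab}=\Psi^*\omega'_{ab}-\nu\omega_{ab}\in H^2(X^\circ/G)$. It
defines a $G$-invariant homomorphism $H_2(X^\circ)\to\Z$ that kills the
meridians. By the Thom isomorphism, the quotient of $H_2(X^\circ)$ by the
meridians is $H_2(K\times K)=H_2(K)^2$. This module is annihilated by the sum
of the elements of $G$ in the group ring, so the homomorphism is zero. The
exact sequence
\[
0\to H^2(G)\to H^2(X^\circ/G)\to H^2(X^\circ)
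\]
shows that $\xi_{ab}$ comes from $H^2(G)$.

Choose $P\subset K/G$ by removing a slightly larger ball from $L$. The boundary
of a thin tube around $\Delta_g/G$ gives $\psi_g:P\times S^2\to X^\circ/G$.
Lemma~\ref{lem:cup} applies both to $\psi_g$ and to $\Psi\psi_g$. For
$g\ne a,b$ it yields $\xi_{ab}=\Theta(a,g,b)\,t$, where
\[
\Theta=q_2'e_{q_1'}+q_1'e_{q_2'}-\nu q_2e_{q_1}-\nu q_1e_{q_2}
\]
takes values in $\Z_m$. So $\Theta$ does not depend on its middle argument. It
is invariant under cyclic permutations of the arguments, and hence is constant
on ordered triples of distinct elements.

Look at the vectors $(e_{q_1'},e_{q_2'},e_{q_1},e_{q_2})\in\{0,1\}^4$ that
arise from such triples. No two of them differ in exactly one entry, because
the coefficients of $\Theta$ are nonzero. Reversing a triple changes all four
entries, so no two differ in exactly three entries either. The sum of the
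entries thus has constant parity, which says that
$\ep_{q_1'}\ep_{q_2'}=\pm\ep_{q_1}\ep_{q_2}$.

Proposition~\ref{prop:orders} finishes the proof unless $q_2=\pm q_1$ and
$q_2'=\pm q_1'$. In that case $\Theta$ differs from
$\pm2q_1'e_{q_1'}\pm2q_1e_{q_1}$ by a constant, as $e_{-q}=1-e_q$. Both
coefficients are nonzero, so $e_{q_1'}+e_{q_1}$ has constant parity, and
$q_1'=\pm q_1$.
\end{proof}

\section{Connected sums}

We will use the following facts, which depend on geometrization; see
\cite[Chapters 1 and 2]{AFW}, and \cite{Mil} for the list in (c).

\begin{enumerate}
\item[(a)] A closed oriented 3-manifold is an oriented connected sum of copies
of $S^1\times S^2$, of spherical manifolds, and of aspherical manifolds. The
aspherical ones are covered by $\R^3$, and their groups are freely
indecomposable and not cyclic.
\item[(b)] Every isomorphism between the groups of closed orientable aspherical
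3-manifolds is induced by a homeomorphism. A spherical manifold with cyclic
group is a lens space (we include $S^3$). Spherical manifolds with isomorphic
noncyclic groups are homeomorphic.
\item[(c)] The group of a spherical manifold, if not cyclic, is the product of
one of the following groups with a cyclic group of coprime order.
\[
\begin{array}{l|ccccc}
\text{group}&Q_{8k}&P_{48}&P_{120}&D_{2^k(2l+1)}&P'_{8\cdot3^k}\\ \hline
\text{abelianization}&\Z_2^2&\Z_2&0&\Z_{2^k}&\Z_{3^k}\\
\text{order of derived subgroup}&2k&24&120&2l+1&8
\end{array}
\]
Here $k,l\ge1$, and $k\ge2$ in the fourth family. In particular its order is
divisible by $4$.
\end{enumerate}

We also need an elementary remark on direct products.

\begin{Lem}\label{lem:prod}
Let $\Gamma_1,\dots,\Gamma_k$ be directly indecomposable groups with trivial
center. Every direct factor of $\prod\Gamma_i$ is the product of some of the
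$\Gamma_i$.
\end{Lem}

\begin{proof}
If $\prod\Gamma_i=A\times B$, then $A$ and $B$ are the centralizers of each
other. Centralizers in a product are computed coordinatewise, so
$A=\prod(A\cap\Gamma_i)$ and $B=\prod(B\cap\Gamma_i)$. Hence
$\Gamma_i=(A\cap\Gamma_i)\times(B\cap\Gamma_i)$, and one factor is trivial.
\end{proof}

\begin{Thm}\label{thm:sum}
Let $M,M'$ be closed connected orientable 3-manifolds, with $M$ not prime. If
$F_n(M)\simeq F_n(M')$ for some $n\ge2$, then $M$ and $M'$ are homeomorphic.
\end{Thm}

\begin{proof}
Let $f$ be a homotopy equivalence, $\wt f$ a lift to the universal coverings,
and $\pi,\pi'$ the groups of $M,M'$. Being a nontrivial free product, $\pi$ has
trivial center and is directly indecomposable. By Lemma~\ref{lem:prod}, after
renumbering the points, $f$ induces on $\pi^n$ a product
$\theta_1\times\dots\times\theta_n$ of isomorphisms $\pi\to\pi'$. If
$\pi=\Z_2*\Z_2$, both manifolds are $\R P^3\#\R P^3$. We exclude this case.
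Then $\pi$ has infinitely many ends, and its nontrivial conjugacy classes are
infinite.

For any closed oriented 3-manifold with infinite group, the reduced homology
of $\wt M$ is torsion free and concentrated in degree $2$. In particular
$H_3(\wt M^n)=0$. The diagonals $y_j=\gamma y_i$ have codimension $3$ and meet
in codimension at least $6$. So the sequence of the pair
$(\wt M^n,\wt F_n(M))$ and the Thom isomorphism give an exact sequence
\begin{equation}\label{eq:seq}
0\to\bigoplus_{i<j}\Z[\pi]\to H_2(\wt F_n(M))\to H_2(\wt M)^n\to0,
\end{equation}
whose first term has the meridians $\mu_{ij}(\gamma)$ as a basis.

In our situation no nonzero class $z\in H_2(\wt M)$ is fixed by $\pi$. Indeed
$z$ has nonzero intersection number with some proper line $\ell$, by
Poincar\'e duality. The action is cocompact, and $\wt M$ has an end different
from the ends of $\ell$. A cycle representing $z$ can be translated towards
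that end until it misses $\ell$, and this translate is not homologous to $z$.
The same holds for $M'$.

\begin{Lem}\label{lem:mer}
For $i<j$ there is $\gamma_{ij}\in\pi'$ with
$\wt f_*\mu_{ij}(1)=\pm\mu'_{ij}(\gamma_{ij})$.
\end{Lem}

\begin{proof}
By \eqref{eq:mer}, the class $\wt f_*\mu_{ij}(1)$ is fixed by the image in
$(\pi')^n$ of the subgroup $\{g_i=g_j\}$ of $\pi^n$. This image surjects onto
each factor, so the class maps to zero in $H_2(\wt M')^n$. It is therefore a
finite combination of meridians. The image also surjects onto each pair of
factors other than $(i,j)$, so only meridians $\mu'_{ij}(\gamma)$ occur. The
finite set of the $\gamma$ that occur is invariant under
$\gamma\mapsto\theta_j(g)\gamma\theta_i(g)^{-1}$ for all $g\in\pi$. If
$\gamma,\gamma'$ belong to it, then $\gamma^{-1}\gamma'$ has finite conjugacy
class, and so $\gamma=\gamma'$. The remaining coefficient is $\pm1$, since
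$\mu_{ij}(1)$ is indivisible by \eqref{eq:seq}.
\end{proof}

Composing $\wt f$ with a deck transformation, we arrange that $\gamma_{12}=1$.
The invariance just used then gives $\theta_1=\theta_2$; call this isomorphism
$\theta$. Consider the composite
\[
\Phi:\wt F_2(M)\longrightarrow\wt F_n(M)\xrightarrow{\ \wt f\ }
\wt F_n(M')\longrightarrow\wt F_2(M'),
\]
where the last map keeps the first two points and the first is the section of
Section~\ref{sec:lens}. It is equivariant with respect to
$\theta\times\theta$. The section sends $\mu_{12}(\gamma)$ to
$\mu_{12}(\gamma)$ plus meridians with other pairs of indices, and the last map
kills meridians of that kind. Hence, for a fixed sign $\nu$,
\begin{equation}\label{eq:Phi}
\Phi_*\mu_{12}(\gamma)=\nu\,\mu'_{12}(\theta\gamma)\qquad(\gamma\in\pi).
\end{equation}

\begin{Lem}
The isomorphism $\theta$ is induced by a homotopy equivalence $h:M\to M'$.
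\end{Lem}

\begin{proof}
By Lemma~\ref{lem:mer} and equivariance, $\wt f_*$ maps the span of the
meridians onto the span of the meridians. So it induces an isomorphism
$H_2(\wt M)^n\to H_2(\wt M')^n$. This isomorphism is diagonal, since for
$j\ne i$ the $i$th summand is fixed by the $j$th copy of $\pi$. Let $h$ be the
composite of the section $M\to F_n(M)$, of $f$, and of the first projection. It
induces $\theta$ on fundamental groups, and the first diagonal entry on
$H_2(\wt M)$. By Whitehead's theorem it is a homotopy equivalence.
\end{proof}

Orient $M'$ so that $h$ has degree one; this can only change $\nu$. Let $M_i$
be the aspherical and the nontrivial spherical summands of $M$, with groups
$G_i$. By the Kurosh subgroup theorem, $M$ and $M'$ have the same number of
summands $S^1\times S^2$, and the other summands $M_i'$ of $M'$ can be indexed
so that $\theta(G_i)$ is conjugate to $G_i'$. The image of $[M]$ in
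$H_3(\pi)=\bigoplus H_3(G_i)$ is $\sum[M_i]$. Therefore the isomorphism
$G_i\to G_i'$ determined by $\theta$ carries $[M_i]\in H_3(G_i)$ to $[M_i']$.
It remains to find orientation preserving homeomorphisms $M_i\to M_i'$. For
aspherical summands they are provided by (b). For spherical ones, recall that
$H_3(G_i)$ is cyclic of order $|G_i|$ and is generated by $[M_i]$.

Suppose $G_i$ is finite and not cyclic. By (b) there is a homeomorphism
$M_i\to M_i'$. If it reversed orientation, $G_i$ would have an automorphism
$\beta$ acting as $-1$ on $H_3(G_i)$. Passing to an odd power, we may assume
that the order of $\beta$ is a power of $2$. Then $\beta$ preserves a Sylow
2-subgroup $S$, and $|S|\ge4$ by (c). The 2-group $S\rtimes\langle\beta\rangle$
has a normal subgroup $C\subset S$ of order $4$, which is cyclic because it
acts freely on $S^3$. Every automorphism of $C$ acts trivially on
$H_3(C)=\Z_4$. This group injects into $H_3(G_i)$, as its generator maps to
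$[G_i:C]$ times a generator. We have reached a contradiction.

Suppose finally that $G_i=G=\Z_m$, and write $M_i=L$, $M_i'=L'$. Identify
$\theta(G)$ with $G$ by means of $\theta$. We claim that the weights of $L$ and
$L'$ then agree up to order and signs. This is automatic for $m\le4$, so let
$m\ge5$. Let $K\subset\wt M$ and $K'\subset\wt M'$ be the lifts of the
punctured summands that are preserved by $G$. The translates of $K$ by
elements outside $G$ are disjoint from $K$, so $X^\circ\subset\wt F_2(M)$.

The inclusion $K'\subset S^3$ extends to a $G$-equivariant embedding
$\rho:\wt M'\to S^3$. Indeed, $\wt M'$ is a tree of pieces glued along
2-spheres. By (a) each piece is $S^3$, $\R^3$ or $S^2\times\R$ with open balls
removed, and so embeds in $S^3$. Starting from $K'$, we place each new piece in
the vacant ball bounded by the sphere along which it is attached. Since $G$
permutes freely the balls of $S^3\setminus K'$, we can do this inside one of
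them and translate.

Now $\rho\times\rho$ maps $\wt F_2(M')$ into $\wt F_2(L')$. By \eqref{eq:Phi},
the restriction of $(\rho\times\rho)\Phi$ to $X^\circ$ satisfies the hypotheses
of Proposition~\ref{prop:punct}, and the claim follows. So there is an isometry
$L\to L'$ inducing the given isomorphism of groups. That isomorphism carries
$[L]$ to $[L']$ in $H_3(G)=\Z_m$, so the isometry preserves orientation if
$m\ge3$. For $m=2$ we use that $\R P^3$ has an orientation reversing
homeomorphism.
\end{proof}

\section{Generalizations}

We first remove the restriction to two points in Theorem~\ref{thm:two}.

\begin{Thm}\label{thm:n}
Let $L,L'$ be lens spaces and $n\ge2$. If $\wt F_n(L)$ and $\wt F_n(L')$ are
rationally homotopy equivalent, then $L$ and $L'$ are homeomorphic.
\end{Thm}

\begin{proof}
We use rational coefficients. The space $\wt F_n(L)$ is the top of a tower of
bundles with sections over $S^3$, with fibers $\vee_{jm-1}S^2$ up to homotopy,
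for $1\le j<n$. So $H_2$ is spanned by the meridians and has dimension
$\sum_j(jm-1)$. This determines $m$, and we may assume $m\ge5$. By the Serre
spectral sequence, the projection to $S^3$ is an isomorphism on $H^3$.

Let $U_{ij}\subset H^2(\wt F_n(L))$ be the pullback of $V^*$ by the projection
to the points $i,j$. Its elements have square zero, because $H^4(X)=0$.
Conversely, let $\alpha\in H^2$ satisfy $\alpha^2=0$, and put
$\alpha_{ij}(g)=\alpha(\mu_{ij}(g))$. For distinct indices we have
\begin{gather}
\alpha_{ij}(g)\,\alpha_{kl}(h)=0,\label{eq:one}\\
\alpha_{ij}(g)\bigl(\alpha_{jk}(h)-\alpha_{ki}(-g-h)\bigr)=0.\label{eq:two}
\end{gather}
Both follow by evaluating $\alpha^2$ on a copy of $S^2\times S^2$, as for
Euclidean configuration spaces \cite{C}. For the first we take the product of
two meridians. For the second, $y_j$ runs over a very small sphere around
$gy_i$, while $y_k$ runs over a small sphere enclosing $(g+h)y_i$ and $hy_j$.
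The latter sphere represents $\mu_{jk}(h)-\mu_{ki}(-g-h)$.

Suppose that $\alpha_{ij}\ne0$ for just one unordered pair $\{i,j\}$. The
relation $\sum_{k\ne j}\sum_g\mu_{kj}(g)=0$ shows that $\alpha_{ij}$ has sum
zero, so $\alpha\in U_{ij}$. Suppose instead that there are at least two such
pairs. By \eqref{eq:one} we may call two of them $\{i,j\}$ and $\{j,k\}$. By
\eqref{eq:two} and its cyclic permutations, if two of the numbers
$\alpha_{ij}(g)$, $\alpha_{jk}(h)$, $\alpha_{ki}(-g-h)$ are nonzero, then all
three are equal. Hence $\alpha_{ki}\ne0$, and all the nonzero values of
$\alpha_{ij},\alpha_{jk},\alpha_{ki}$ coincide. The components for the other
pairs vanish by \eqref{eq:one}. We conclude that the classes of square zero lie
in the union of the $U_{ij}$ and of finitely many lines.

A rational equivalence $f$ therefore pulls $U'_{12}$ back to some $U_{ij}$,
which after renumbering is $U_{12}$. Compose $f$ with the section
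$X\to\wt F_n(L)$ and with the projection $\wt F_n(L')\to X'$. The resulting
map between the rationalizations of $X$ and $X'$ is an isomorphism on $H^2$ and
$H^3$. It is then an isomorphism on $H^5=H^2\otimes H^3$, and so is a rational
equivalence. Theorem~\ref{thm:two} applies.
\end{proof}

We can now prove the main result.

\begin{Thm}\label{thm:main}
Let $M,M'$ be closed connected orientable 3-manifolds, and let $n\ge2$. The
following are equivalent:
\begin{enumerate}
\item $M$ and $M'$ are homeomorphic;
\item $F_n(M)$ and $F_n(M')$ are homotopy equivalent;
\item $C_n(M)$ and $C_n(M')$ are homotopy equivalent.
\end{enumerate}
\end{Thm}

\begin{proof}
Clearly (1) implies (2) and (3). For the converse, note that the groups of
$F_n(M)$ and $C_n(M)$ are $\pi^n$ and $\pi^n\rtimes\Sigma_n$, with
abelianizations $H_1(M)^n$ and $H_1(M)\oplus\Z_2$. So either hypothesis implies
that $\pi$ and $\pi'$ have the same order and the same abelianization.

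\emph{Finite groups.} The table in (c) shows that these two invariants
determine the group of a spherical manifold. If $\pi$ is not cyclic we conclude
by (b). If it is cyclic we apply Theorem~\ref{thm:n}, since $F_n$ and $C_n$
have the same universal covering.

\emph{Infinite groups, ordered case.} By Theorem~\ref{thm:sum} we may assume
that both manifolds are prime. If one of them is $S^1\times S^2$, then
$\pi^n\cong(\pi')^n\cong\Z^n$, and so is the other. Otherwise both are
aspherical, and by (b) it suffices to show $\pi\cong\pi'$.

Suppose that $\pi$, and hence $\pi'$, has trivial center. These groups are
torsion free and do not contain $\Z^4$, so each is a product of at most three
directly indecomposable groups. Lemma~\ref{lem:prod}, applied to
$\pi^n\cong(\pi')^n$, shows that the factors and their multiplicities agree.

Suppose that the centers $Z$ and $Z'$ are nontrivial. Then both manifolds are
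Seifert fibered \cite{CJ,Gab}, and there are two possibilities for each (see
\cite{Sc}). Either $M$ is a circle bundle over the torus and $\pi$ is
nilpotent, or $\Gamma=\pi/Z$ is a nonabelian cocompact discrete group of
orientation preserving isometries of the Euclidean or hyperbolic plane. In the
second case the centralizers of nontrivial elements of $\Gamma$ are abelian, so
$\Gamma$ has trivial center and is directly indecomposable. In particular
$\pi$ is not nilpotent, and so $M$ and $M'$ fall in the same case.

In the first case $M$ is determined by $H_1(M)=\Z^2\oplus\Z/e\Z$, where $e$ is
the Euler number. In the second case consider
\[
\theta:\pi\xrightarrow{\ \mathrm{diag}\ }\pi^n\xrightarrow{\ f_*\ }(\pi')^n
\xrightarrow{\ \mathrm{pr}_1\ }\pi',
\]
where $f$ is the given equivalence. By Lemma~\ref{lem:prod}, the isomorphism
$\Gamma^n\to(\Gamma')^n$ induced by $f_*$ maps factors to factors. Thus
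$\theta$ induces an isomorphism $\Gamma\to\Gamma'$. By \eqref{eq:mer} and
\eqref{eq:seq}, the kernel of the action of $\pi^n$ on $\pi_2(F_n(M))$ is the
diagonal copy of $Z$. So $f_*$ maps it onto the diagonal copy of $Z'$, and
$\theta$ restricts to an isomorphism $Z\to Z'$. Hence $\theta$ is an
isomorphism.

\emph{Infinite groups, unordered case.} By (a), the virtual cohomological
dimension $d=\vcd\pi$ is $1$ or $3$, and $\pi$ contains the group of a closed
aspherical $d$-manifold. So $\Pi=\pi^n\rtimes\Sigma_n$ has $\vcd\Pi=nd$, and
$d$ is the same for $M$ and $M'$. Let $N\subset\Pi$ be generated by the
elements whose centralizer has $\vcd>(n-1)d$. A homotopy equivalence carries
$N$ onto the corresponding subgroup $N'$.

If an element of $\pi^n$ commutes with a given element outside $\pi^n$, then
one of its coordinates is determined by the others. The centralizer of the
given element thus has a subgroup of finite index that embeds in $\pi^{n-1}$.
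Hence $N\subset\pi^n$. On the other hand, if $\gamma\in\pi$ has infinite order,
the centralizer of $(\gamma,1,\dots,1)$ contains $\Z\times\pi^{n-1}$, so this
element and its conjugates lie in $N$.

Unless $\pi=\Z_2*\Z_2$, the group $\pi$ is generated by elements of infinite
order. Indeed it is either torsion free, or of the form $A*B$ with $|A|\ge3$
and $B\ne1$, and in the latter case it is generated by the products $ab$ with
$a\in A\setminus1$, $b\in B\setminus1$. So $N=\pi^n$ has index $n!$. For
$\pi=\Z_2*\Z_2$ we find instead $N=\Z^n$, of index $2^nn!$. Therefore either
both manifolds are $\R P^3\#\R P^3$, or the equivalence lifts to an equivalence
$F_n(M)\to F_n(M')$ and the ordered case applies.
\end{proof}

The proof uses orientability through \eqref{eq:mer} and the classification
results (a)--(c), and we have not decided whether the theorem holds without
it. It is also natural to ask how much of a lens space of dimension at least
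five is remembered by its configuration spaces.

\end{document}
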